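# Expectation Consistent Inference Is Exact up to a Constant: Evidence and Posterior Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Expectation consistent (EC) inference replaces a high-dimensional posterior by scalar problems. We bound the resulting error for generalized linear models with an orthogonally invariant design, an i.i.d. prior, and a separable channel that contains Gaussian noise. No convexity or high-temperature condition is imposed. The main hypothesis is that state evolution keeps a unique stable fixed point as coordinates of the signal are revealed. We prove that an orthogonalized form of generalized EC computes the log-evidence, a quantity of order $N$, with an error that is bounded in probability. Applied one variable at a time, it samples from a law within bounded Kullback–Leibler divergence of the entire $N$-dimensional posterior. Reweighting then gives polynomial-time algorithms that sample with vanishing total variation error and compute the evidence with vanishing relative error.

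## I. Introduction

Let $x\in\mathbb R^N$ have i.i.d. entries with law $\pi$, and suppose it is observed through the generalized linear model (GLM)
$$
y_m\sim K(\cdot\,|\,z_m+w_m),\qquad z=Ax,\qquad w\sim\mathcal N(0,I_M), \tag{1}
$$
where $K$ is a Markov kernel. Examples are standard linear regression (SLR), $y=Ax+w$, as well as probit regression and quantized or clipped measurements. The posterior is
$$
p(dx|y,A)=Z^{-1}p(y|Ax)\,\pi^{\otimes N}(dx). \tag{2}
$$
We study two tasks when $M$ is proportional to $N$.

- **Evidence:** compute the normalizing constant $Z$.
- **Sampling:** draw from (2) with small total variation error.

EC inference [2] and its generalization GEC, due to Fletcher, Sahraee-Ardakan, Rangan and Schniter [1], approximate (2) by matching moments between tractable beliefs. The authors of [1] connected the GEC fixed points to the replica prediction of [3] and left their accuracy open. State evolution for these iterations under orthogonally invariant designs was later proved in [4]–[6]; see also [7]. It describes the algorithm, but does not compare it with the posterior.

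The limit of $N^{-1}\log Z$ is known for i.i.d. Gaussian designs [8], [9]. For orthogonally invariant SLR it is known for certain product ensembles [10] and at high temperature [11]. These results allow an error $o(N)$ in $\log Z$. Finer estimates exist for a spherical prior [12].

For SLR with Gaussian designs, message passing gives samplers with Wasserstein error $o(\sqrt N)$ [13] or smoothed Kullback–Leibler (KL) error $o(N)$ [14]. Total variation guarantees are available when $M/N$ is large [15] or the signal is sufficiently sparse [16], [17]. They are also known for some spin glass and synchronization models [18]–[20].

The contributions of this paper are as follows.

- **Evidence:** After $O(\log N)$ steps, an orthogonalized form of GEC returns $\log Z$ up to $O(1)$ in probability (Theorem 1).
- **Joint posterior:** Sequential use of its beliefs gives a law within expected KL divergence $O(1)$ of (2), with no normalization by $N$ (Theorem 2).
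- **Asymptotically exact inference:** Both tasks can be solved with vanishing error in polynomial time (Theorem 3). To our knowledge, no published result gives this for general spectra, or for nonlinear channels with such priors, in the proportional regime.
- **Relation to the replica prediction:** The replica-symmetric value of $\mathbb E\log Z$ is correct up to $O(1)$.

The proof has three parts. The GEC evidence is a martingale when the data are independent of the design. State evolution has bias $O(1/N)$ over logarithmically many steps. Finally, the chain rule converts these facts about the algorithm into facts about the posterior.

Several ideas are borrowed. The conditioning method comes from [21], [4], [5], and earlier finite-sample analyses include [22], [23]. The chain rule argument is a finite-$N$ area theorem in the spirit of [24]. Decimation guided by message passing is studied in [25], [26] and, for sampling in total variation, in [20]. Upgrading a bounded KL error by reweighting appears in [19], and our version uses the truncation argument of [27].

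## II. The Orthogonalized GEC Algorithm

### A. Nodes and Beliefs

Write $A=USV^{\mathsf T}$, with singular values $\sigma_i$ padded by zeros, and set
$$
s_1=x,\qquad s_2=V^{\mathsf T}x,\qquad s_3=Ss_2,\qquad s_4=Us_3=z .
$$
We call the index $a$ of $s_a$ a *port*. The *input node* holds port 1, the *linear node* holds ports 2 and 3, and the *output node* holds port 4. The *edges* are $\{1,2\}$ and $\{3,4\}$. Port $a$ has dimension $n_a$ and a partner $a'$ on its edge, and $s_{a'}=O_as_a$ with $O_a$ orthogonal. Inner products $\langle\cdot,\cdot\rangle$ and norms $\|\cdot\|$ of vectors at port $a$ are normalized by $n_a$.

Each node splits into *rows*. Row $i$ consists of the $i$th entries of the node's signals and some data $D_i$. Initially, output row $m$ has the datum $y_m$ and other rows have none. For SLR we delete ports 3 and 4, and give the entries of $U^{\mathsf T}y$ to the rows of the linear node. In either case the last node is called the *top node*.

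Put $v_1=v_2=\mathbb Ex_1^2$ and $v_3=v_4=v_1\operatorname{tr}(S^{\mathsf T}S)/M$. In the *decoupled model* $\bar{\mathbb P}$, the vectors
$$
s_1\sim\pi^{\otimes N},\qquad s_2\sim\mathcal N(0,v_2I),\qquad s_4\sim\mathcal N(0,v_4I)
$$
are independent, $s_3=Ss_2$, and each row generates its data as in the true model. The rows are then independent. We take $Z$ to be the density of the data given $A$ with respect to $\bar{\mathbb P}$.

For fields $h_a\in\mathbb R^{n_a}$ and precisions $\gamma_a\ge0$, the *belief* of row $i$ is
$$
b_i(ds)=Z_i^{-1}\exp\Big[\sum_a\big(h_{ai}s_a-\tfrac12\gamma_as_a^2\big)\Big]\,\bar{\mathbb P}(ds|D_i), \tag{3}
$$
where the sum is over the ports of the row. Let $m_a$ and $C_{ab}$ be the vectors, at port $a$, of belief means and covariances.

### B. State Evolution

The *ideal fields* are $h_a=\gamma_as_a+\mathcal N(0,\gamma_aI)$. With these fields define
$$
\mathcal E_a(\gamma)=\bar{\mathbb E}\langle C_{aa},\mathbf 1\rangle,\qquad G_a(\gamma)=\frac1{\mathcal E_a(\gamma)}-\frac1{v_a}-\gamma_a,\qquad \eta_a=\frac1{v_a}+\gamma_a+\gamma_{a'} .
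$$
*State evolution* starts at $\gamma=0$ and repeats the update $\gamma_{a'}\leftarrow G_a(\gamma)$. One *sweep* takes $a=4,2,1,3$ in turn, or $a=2,1$ for SLR.

Comparison with a linear estimator gives $G_a\ge0$. The standard identity $\partial_b\mathcal E_a=-\bar{\mathbb E}\|C_{ab}\|^2$ [28] gives
$$
\partial_bG_a=\mathcal E_a^{-2}\,\bar{\mathbb E}\|C_{ab}-1_{a=b}\,\mathcal E_a\mathbf 1\|^2\ge0 . \tag{4}
$$
Hence the precisions increase.

Let $I_i(\gamma)$ be the mutual information between the signals and ideal fields of row $i$, given $D_i$. The replica-symmetric potential is
$$
\Phi(\gamma)=\sum_{\text{edges }e}\frac{n_e}2\log(v_e\eta_e)-\sum_{\text{rows }i}I_i(\gamma). \tag{5}
$$
The I-MMSE relation gives $\partial_a\Phi=\frac{n_a}2(\eta_a^{-1}-\mathcal E_a)$. So the fixed points of state evolution are the stationary points of $\Phi$.

### C. Algorithm Description

The algorithm keeps a subspace $\mathcal V_a$ at each port. Let $P_a$ project onto it.

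**Algorithm 1 (orthogonalized GEC).** Start from $h_a=\hat s_a=0$, $\gamma=0$ and $\mathcal V_a=\{0\}$. For $k=1,\dots,T$, let $a$ be the next port of the sweep and do the following.

1. Set $\eta=\eta_a$, $\eta'=1/\mathcal E_a(\gamma)$ and $\beta_k=(1/\eta-1/\eta')^{1/2}$.
2. Set $q_k=P_a^\perp m_a/\|P_a^\perp m_a\|$. If this is undefined, take any unit vector in $\mathcal V_a^\perp$.
3. Draw $\zeta_k\sim\mathcal N(0,I)$ and set $\tilde q_k=\|P_a^\perp\zeta_k\|\,q_k+P_a\zeta_k$.
4. Set $\hat s_a\leftarrow\hat s_a+\beta_k\tilde q_k$ and $\hat s_{a'}\leftarrow O_a\hat s_a$.
5. Set $\gamma_{a'}\leftarrow G_a(\gamma)$ and $h_{a'}\leftarrow O_a(\eta'\hat s_a-h_a)$.
6. Adjoin $q_k$ to $\mathcal V_a$ and $O_aq_k$ to $\mathcal V_{a'}$.

We say that $a$ *sends* and $a'$ *receives*. The output consists of the beliefs (3) and the EC evidence
$$
\hat Z=\prod_iZ_i\;\prod_e(v_e\eta_e)^{n_e/2}\exp\big[-\tfrac12n_e\eta_e\|\hat s_e\|^2\big]. \tag{6}
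$$

Line 5 is the scaled GEC update of [1], with precisions taken from state evolution. GEC would set $\hat s_a=m_a$. Lines 2–4 instead orthogonalize the increment, prescribe its length, and add a small dither. The two rules agree on the ideal trajectory of Appendix B.

### D. Assumptions and Examples

**Assumption 1.**

(a) The prior $\pi$ is sub-Gaussian, and is neither Gaussian nor a point mass.

(b) $U$ and $V$ are independent Haar matrices; for SLR, $U$ may be any fixed orthogonal matrix. The $\sigma_i$ are deterministic and uniformly bounded, and $M/N\to\delta\in(0,\infty)$. The eigenvalue distribution of $S^{\mathsf T}S$ converges to a law $\mu$ that is not a point mass.

(c) Either the model is SLR, or the following holds for a scalar input $z\sim\mathcal N(0,\lim v_4)$. The mean $\mathbb E[z|y]$ is not almost surely zero, and the laws of $z$ given $y$ are not almost surely Gaussian with one common variance.

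Let $\operatorname{mmse}(\gamma)$ be the scalar MMSE function of $\pi$. If all but a fraction $\theta$ of the entries of $x$ are known, then $\mathcal E_1=\theta\operatorname{mmse}(\gamma_1)$.

**Assumption 2.** For every $\theta\in(0,1]$, the limiting state evolution with $\mathcal E_1=\theta\operatorname{mmse}(\gamma_1)$ has exactly one fixed point. The Jacobian of one sweep at that point has spectral radius less than one.

This condition excludes a phase transition during decimation, the obstruction predicted for sequential samplers in [26].

For the last example below, let $\mathcal F(\tau)=(\tau-\mathcal E_4)/\tau^2$, where $\tau=(1/v_4+\gamma_4)^{-1}$. For SLR, $\mathcal F(\tau)=1/(1+\tau)$.

**Proposition 1.** Under Assumption 1, Assumption 2 holds in each of the following cases.

(a) The model is SLR and $\pi$ is log-concave.

(b) The model is SLR, $\pi$ has finite support or is Bernoulli–Gaussian,
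$$
\mu((0,\infty))>\delta_*:=\sup_\gamma\gamma\operatorname{mmse}(\gamma),
$$
and $S$ is multiplied by a sufficiently large constant.

(c) $A$ has i.i.d. $\mathcal N(0,s/N)$ entries, and for every $\theta$ the map $v\mapsto\theta\operatorname{mmse}(\delta s\mathcal F(sv))$ on $(0,v_1]$ has slope less than one at each fixed point. For any prior, channel and $s$, this holds once $\delta$ is large enough.

*Proof.* See Appendix E. ∎

The constant $\delta_*$ is the noiseless recovery threshold of Bayes AMP, about $0.49$ for signs. Thus (b) covers low-noise compressed sensing down to that threshold, for every spectral shape. In (c), our results apply conditionally on $S$, which satisfies Assumption 1(b) almost surely.

From now on, $T=\lceil C_0\log N\rceil$ for a sufficiently large constant $C_0$, and $N$ is large. The constants $c,C$ do not depend on $N$. Probabilities include the signal, the design, the data and the algorithm's randomness.

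## III. Accuracy of the Evidence

We begin with a one-sided bound that is exact at finite $N$.

**Lemma 1.** $\mathbb E[\hat Z/Z]\le1$.

*Proof.* It suffices to show that $\hat Z$ has mean one when the data follow $\bar{\mathbb P}$ independently of the Haar matrices. In that case, given the past, $O_aq_k$ is uniform on the unit sphere of $\mathcal V_{a'}^\perp$. So $O_a\tilde q_k$ is standard Gaussian.

Step $k$ changes $h_{a'}$ by $\eta'\hat s_{a'}^{\rm new}-\eta\hat s_{a'}^{\rm old}$ and $\gamma_{a'}$ by $\eta'-\eta$. It therefore multiplies (6) by
$$
\int\frac{\mathcal N(s;\,\hat s^{\rm old}_{a'}+\beta_kO_a\tilde q_k,\;I/\eta')}{\mathcal N(s;\,\hat s^{\rm old}_{a'},\;I/\eta)}\,b(ds),
$$
where $b$ is the old belief on $s_{a'}$. Since $\beta_k^2+1/\eta'=1/\eta$, the integrand has conditional mean one. Thus (6) is a martingale starting at one. ∎

**Theorem 1.** Under Assumptions 1 and 2, state evolution has a unique fixed point $\gamma^*$, and
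$$
|\mathbb E\log Z-\Phi(\gamma^*)|\le C .
$$
Moreover, for every $t>0$,
$$
\mathbb P\big(|\log\hat Z-\log Z|>t\big)\le C/t+N^{-2}.
$$

*Proof.* See Appendix C. ∎

## IV. Posterior Sampling

### A. Sequential Sampler

The sampler generates additional data until the posterior factorizes. To *draw* a new datum for row $i$, run Algorithm 1 on the current data, sample the row's signal from $b_i$, and sample the datum from its law given that signal and $D_i$. The datum is appended to $D_i$. Let $\theta_0<1/2$ be the constant of Lemma 2.

**Stage 1.** Draw $x_1,\dots,x_{\lceil(1-\theta_0)N\rceil}$.

**Stage 2** (omitted for SLR). For $m=1,\dots,M$, draw $z_m+w_m$. For even $m$, draw with it a second observation of $z_m$ in independent unit Gaussian noise.

**Stage 3.** The data of top row $i$ now amount to a Gaussian observation with some signal-to-noise ratio $\lambda_i$. Let $\lambda^*=\max_i\lambda_i$. Make passes $j=0,\dots,\lceil\log_2N\rceil$. In each pass, visit the rows in decreasing order of $\lambda_i$ and draw an independent Gaussian observation that halves the gap $\lambda^*-\lambda_i$. Then close the remaining gaps with observations sampled from $\bar{\mathbb P}(\cdot|D_i)$.

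The top node is now *flat*: its data amount to an observation of its signal in white noise, which can be rotated to the node below. If the top was the output node, we obtain an SLR instance with ratios $\lambda^*\sigma_i^2$, and repeat Stage 3 on it. Otherwise we obtain $x$ plus white noise. The posterior is then a product measure, and we sample the remaining coordinates from it.

Let $Q(\cdot|y,A)$ be the law of the resulting vector $x$.

**Theorem 2.** Under Assumptions 1 and 2,
$$
\mathbb E\,D\big(p(\cdot|y,A)\,\|\,Q(\cdot|y,A)\big)\le C .
$$
In addition, the beliefs used in Stage 1 satisfy
$$
\sum_{n<N/2}\mathbb E\,D\big(p(dx_{n+1}|y,A,x_1,\dots,x_n)\,\|\,b_{n+1}\big)\le C .
$$

*Proof.* See Appendix C. ∎

### B. Removing the Remaining Error

We count real arithmetic, and integrals and random draws within a single row, as unit operations. One run of the sampler calls Algorithm 1 $O(N\log N)$ times and costs $O(N^3\log^2N)$.

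**Theorem 3.** Under Assumptions 1 and 2, from $n\ge2$ independent runs one can compute a sample with law $Q_n(\cdot|y,A)$ and a number $\hat Z_n$ such that
$$
\mathbb E\,\big\|Q_n(\cdot|y,A)-p(\cdot|y,A)\big\|_{\rm TV}\le\frac C{\log n},\qquad \mathbb E\Big|\frac{\hat Z_n}Z-1\Big|\le\frac C{\log n}.
$$
In particular, with $n=N$ both errors vanish and the cost is $O(N^4\log^2N)$.

*Proof.* See Appendix D. ∎

## V. Relation to the Replica Prediction

For SLR, the fixed point satisfies
$$
\gamma_1=R_{A^{\mathsf T}A}(-1/\eta_1),\qquad 1/\eta_1=\operatorname{mmse}(\gamma_1),
$$
where $R$ is the $R$-transform. These are the equations of [3] recovered in [1].

The entries of $U^{\mathsf T}y$ have the same second moments in the true and decoupled models. Hence $I(x;y|A)=\frac12\sum_i\log(1+v_1\sigma_i^2)-\mathbb E\log Z$. Theorem 1 therefore gives
$$
I(x;y|A)=N I_\pi(\gamma_1)+\frac12\sum_{i=1}^N\log\frac{\eta_1-\gamma_1+\sigma_i^2}{\eta_1}+O(1),
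$$
where $I_\pi$ is the mutual information of the scalar Gaussian channel.

Our results concern the correctly specified model and the orthogonalized iteration. We do not claim that unmodified GEC converges, or that Assumption 2 is necessary for efficient inference.

## Appendix A: State Evolution Along the Sampler

A *state* specifies which data are present. Set $\varepsilon=2^{-j}$ in pass $j$ of Stage 3, and $\varepsilon=1$ in Stages 1 and 2.

Let $c_k^2=\eta'-\eta$ be the gain in precision at step $k$. Suppose port $a$ sends at step $k$, after the first sweep. Let $k^-$ be its previous sending step, and let $J(k)$ be the steps between $k^-$ and $k$ at which its node received. There is one such step for each port of the node. Put $\bar c_k^{\,2}=\sum_{j\in J(k)}c_j^2$.

**Lemma 2.** There are $\theta_0\in(0,1/2)$ and $\rho<1$ such that the following hold uniformly over states.

(a) The precisions are bounded and the fixed point $\gamma^*$ is unique. The distance to $\gamma^*$, and the recursion linearized at $\gamma^*$, decay as $C\rho^{2k}$. If the maps $G_a$ of two states differ by at most $t$, their fixed points differ by at most $Ct$.

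(b) Except in flat states, $c_k\asymp1$ in the first sweep. Afterwards $c_k\asymp\varepsilon\bar c_k$ when the top node sends, and $c_k\asymp\bar c_k$ otherwise.

*Proof.* (a) The top data are a randomization of a Gaussian observation with bounded ratio. So $G_{\rm top}\le C$, and therefore $\gamma_3,\gamma_1\le C$, independently of $\theta_0$. For fixed $\theta_0$, the lower bounds on $\mathcal E_1$ and then $\mathcal E_3$ bound $\gamma_2$ and $\gamma_4$. The $\mathcal E_a$ have bounded second derivatives, since these are expectations of polynomials in belief moments.

Consider states after Stage 1, and put $\tau_a=(1/v_a+\gamma_a)^{-1}$ for $a=2,4$. The updates of these variables are
$$
\tau_2=\frac{\mathcal E_1}{1-\gamma_1\mathcal E_1},\qquad \tau_4=\frac{\mathcal E_3}{1-\gamma_3\mathcal E_3},\qquad \mathcal E_3=\frac1M\sum_i\frac{\sigma_i^2\tau_2}{1+\sigma_i^2\gamma_3\tau_2}.
$$
So $(\tau_2,\tau_4)$ and its derivative in $(\gamma_1,\gamma_3)$ are $O(\theta_0)$.

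Conversely, $(\gamma_1,\gamma_3)$ is Lipschitz in $(\tau_2,\tau_4)$, with a constant independent of $\theta_0$. For the linear node this follows from $\mathcal E_2=N^{-1}\sum_i\tau_2/(1+\sigma_i^2\gamma_3\tau_2)$. A top row has belief variance
$$
\frac\tau{1+\lambda_i\tau}\qquad\text{or}\qquad\frac\tau{1+\tau}+\frac{\tau^2}{(1+\tau)^2}\operatorname{Var}(z+w\,|\,y,h).
$$
Both are $\tau+O(\tau^2)$ in $L^2$, so (4) gives $|dG_{\rm top}/d\tau|\le C$. A sweep is therefore a contraction for small $\theta_0$, which proves (a) for these states.

In Stage 1, the maps converge to their limits in $C^1$, uniformly on compact sets. Each limiting iteration increases to its unique fixed point, and so enters an attracting neighborhood after finitely many steps. This property, uniqueness and stability all persist under small $C^1$ perturbations. Compactness of the range of $\theta$ and the implicit function theorem give (a).

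(b) Assumption 1 gives $G_{\rm top}(0)\ge c$. By (4), $\partial_3G_2$ and $\partial_2G_3$ are bounded below. So is $\partial_2G_2$ when $\gamma_3\ge c$, because $\mu$ is not a point mass.

An ideal field with positive precision has full support, and a belief variance that does not depend on the field forces a Gaussian law. Thus Assumption 1 and compactness bound $\partial_1G_1$ below on $\gamma_1\ge c$. They do the same for $\partial G_{\rm top}$ in Stage 1 and the first half of Stage 2. In the second half of Stage 2, the two different Gaussian ratios give this bound.

Within a pass of Stage 3, the order of the visits ensures that no difference $\lambda_i-\lambda_l$ shrinks by more than half. The empirical variance of the $\lambda_i$ is therefore of order $\varepsilon^2$, and so is $\partial G_{\rm top}$.

Now integrate these derivatives over the increments of $\gamma$. At port 3 only the lower bound on $\partial_2G_3$ is needed, because there $J(k)=\{k-3,k-1\}$ and $c_{k-3}\le Cc_{k-2}\le C^2c_{k-1}$. ∎

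## Appendix B: State Evolution with Bias $O(1/N)$

In this appendix and the next, all data follow the true model. Let $D_i^+$ denote $D_i$ together with the next datum of row $i$, if there is one.

**Lemma 3.** Fix a state that is not flat. For each row let $F_i=F_i(D_i^+,h_i)$. Suppose $F_i$ and its first two $h$-derivatives are bounded by $\mathsf a\,(Y_i+|h_i|)^C$, where $Y_i\ge2$ is a function of $D_i^+$ that is uniformly sub-Gaussian under $\bar{\mathbb P}$. Then there is an event $\Omega$, with $\mathbb P(\Omega^c)=O(N^{-r})$ for every $r$, such that
$$
\big|\mathbb E[F_i;\Omega]-\bar{\mathbb E}F_i\big|\le C\mathsf a/N\qquad\text{for all }i .
$$
The first expectation uses the output of Algorithm 1. The second uses ideal fields with the same precisions.

*Proof.* Write $O_k(t)$ for a quantity bounded by $Ck^Ct$. By Lemma 2, $c_k$, $\bar c_k$ and $\beta_k$ are $O(\rho^k)$.

**Step 1: An exact representation.** With $g,g'$ standard Gaussian, we may write $s_2=\vartheta_{01}g$ and $s_4=\vartheta_{02}g'$, where
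$$
\vartheta_0=\big(\|x\|/\|g\|,\ \|s_3\|/\|g'\|\big).
$$
Let $m_a^-\in\mathcal V_a$ be the last mean sent from port $a$, or zero if there is none. Put $e_a=s_a-m_a^-$.

When $a$ sends at step $k$, set $d_k=m_a$ in the first sweep, and afterwards
$$
d_k=u\odot(m_a-m_a^-)/\bar c_k .
$$
Here $u=\mathbf 1$, except at the top node in Stage 3, where $u_i=(\lambda^*-\lambda_i)/\varepsilon$. In that case the vector
$$
(1/v_a+\gamma_a+\lambda^*)m_a-h_a-\varepsilon u\odot m_a
$$
does not change between steps, and $h_a\in\mathcal V_a$. So in all cases $P_a^\perp m_a$ is a positive multiple of $P_a^\perp d_k$.

Let the columns of $B_a$ be the vectors $d_j$ sent from $a$ and the vectors $p_j=O_{a'}q_j$ received at $a$. They span $\mathcal V_a$.

Given the signals, the data and the past, $O_a$ is uniform among orthogonal maps with its known action on $\mathcal V_a$ and $s_a$. At the receiving port, whose index we drop, this gives
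$$
p_k=P^\perp(\alpha_ke+\kappa_kg_k)=\alpha_ke+\kappa_kg_k+Bt_k, \tag{7}
$$
$$
\kappa_k=\frac{\sqrt{1-\chi^2/\nu}}{\|\Pi g_k\|},\qquad\alpha_k=\frac{\chi-\kappa_k\langle P^\perp e,g_k\rangle}\nu,\qquad \chi=\frac{\langle P_a^\perp d_k,e_a\rangle}{\|P_a^\perp d_k\|}. \tag{8}
$$
Here $g_k$ is a fresh standard Gaussian vector, $\nu=\|P^\perp e\|^2$, and $\Pi$ projects away from $B$ and $e$.

We may regard $\zeta_k$ as drawn at the receiving port. With $R_k=\|P^\perp\zeta_k\|$ and $B\tilde t_k=P\zeta_k$, the updates there are
$$
\tilde p_k=R_kp_k+B\tilde t_k,\qquad h\leftarrow h+c_k^2\hat s+\eta'\beta_k\tilde p_k,\qquad\hat s\leftarrow\hat s+\beta_k\tilde p_k . \tag{9}
$$
At the sending port, $\hat s_a$ gains $\beta_k\tilde q_k=B_a\ell_k$, where $B_a$ now includes $d_k$.

Put $\vartheta_k=(\alpha_k,\kappa_k,t_k,R_k,\tilde t_k,\ell_k)$. Then $\vartheta_k=\Psi_k(\Gamma_k)$ for an explicit function $\Psi_k$. The array $\Gamma_k$ lists the inner products among $B,e,d_k,g_k,\zeta_k$ at each end of the edge.

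The data of a top row are a randomization of one observation $\sqrt\lambda\,s_i+w_i$, with $\lambda\le C$. Write this observation as $\sqrt\lambda\,\bar s_i+w_i'$, where $\bar s$ is obtained by replacing $\vartheta_0$ with $\bar\vartheta_0=(\sqrt{v_2},\sqrt{v_4})$.

Let $\omega_i$ collect the row's entries of $x,g,g',w',(g_k),(\zeta_k)$ and its randomization variables. The row's data depend on $\omega_i$ alone. Every other entry in the row is a function of $\omega_i$ and $\vartheta$, and $\Gamma_k$ involves only $\vartheta_{<k}$. Under $\bar{\mathbb P}$ we take $w'$ to be an independent standard Gaussian vector.

**Step 2: The ideal trajectory.** Define $\bar\vartheta_k=\Psi_k(\bar{\mathbb E}\,\Gamma_k(\bar\vartheta_{<k}))$. In this step, inner products include the expectation $\bar{\mathbb E}$. We claim that at every port:

- $h=\gamma s+\sum_jc_jg_j$, summed over its receptions;
- $\hat s=Ps$ and $\|s-\hat s\|^2=1/\eta$;
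- row $i$ of $B$ is a function of $D_i$ and the row's observations $c_js+g_j$.

Assume this before step $k$. Then $m_a$ is the conditional mean given those observations. So $P_am_a=\hat s_a$ and $\|m_a-\hat s_a\|^2=\beta_k^2$. It follows that $q_k=(m_a-\hat s_a)/\beta_k$, that $\chi=\beta_k$, and that the new $\hat s_a$ equals $m_a$.

Directions alternate on each edge, so the receiver has $m^-=\hat s$. Hence
$$
\bar\alpha_k=\beta_k\eta,\qquad\bar\kappa_k=\sqrt{\eta/\eta'},\qquad\bar R_k=1,
$$
and $t_k,\tilde t_k$ vanish. Thus $p_k=\sqrt{\eta/\eta'}\,[c_k(s-\hat s)+g_k]$, and $h$ gains $c_k^2s+c_kg_k$. This proves the claim.

After the first sweep, $d_k$ is a martingale increment, so it is orthogonal to all columns present at time $k^-$. The Gram matrix of $B_a$ is therefore block diagonal, with blocks of size at most two. Lemma 2 gives $\|d_k\|\le C$ and $\|P_a^\perp d_k\|\ge c$, so its eigenvalues lie in $[c,C]$. Also $\nu=1/\eta$ and $1-\chi^2/\nu=\eta/\eta'$ are bounded below.

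The map $\Psi_k$ consists of a bounded number of products, inverses, square roots and Cholesky factorizations of matrices of size $O(k)$. Its first two derivatives are therefore $O_k(1)$ within distance $ck^{-C}$ of the ideal point.

**Step 3: Bounds within a row.** Enlarge $Y_i$ by adding
$$
|\bar s_i|+\big(\log\bar{\mathbb E}[e^{c|\bar s_i|^2}|D_i]\big)^{1/2}+\sup_k\,(|g_{ki}|+|\zeta_{ki}|)/k .
$$
It remains sub-Gaussian. Jensen's inequality gives $Z_i\ge e^{-C(Y_i+|h_i|)^2}$, and hence
$$
\int e^{c|s|^2/2}\,b_i(ds)\le e^{C(Y_i+|h_i|)^2}.
$$
So $\log Z_i$ and each of its derivatives in $(h,\gamma)$ are polynomially bounded in $Y_i+|h_i|$.

Set $W_i=\exp(\log^2Y_i)$, which has all moments. Write $\Delta=\vartheta-\bar\vartheta$, measured in the $\ell^1$ norm. We claim:
$$
\text{if }|\Delta|\le c(kW_i)^{-C},\text{ the row's entries through step }k\text{ and their first two }\vartheta\text{-derivatives are }O_k(W_i^C). \tag{10}
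$$

Suppose first that all entries are within one of their ideal values, which are at most $(kY_i)^C$. Differentiate in a unit direction. Let $H_k$ be the largest derivative of $h$ or $\hat s$ through step $k$, and $H_k'$ the largest derivative of $p$, $\tilde p$ or $d$.

The ideal $t_k$ and $\tilde t_k$ vanish. Also, $d_k$ is an integral of $\nabla m$ against bounded combinations of $1$, $\hat s$ and the $\tilde p_j$, $j\in J(k)$. So (7) and (9) give
$$
\begin{aligned}
H_k'&\le(kY_i)^C\,(1+H_{k-1}+|\Delta|H'_{k-1}),\\
H_k&\le H_{k-1}+(kY_i)^C\,[1+(\rho^k+|\Delta|)(H_{k-1}+H_k')] .
\end{aligned}
$$
Absorb the $|\Delta|$ term in the first line and substitute into the second. Since $\prod_k(1+\rho^k(kY_i)^C)\le CW_i^{C'}$, Gronwall's inequality bounds the first derivatives.

Second derivatives obey the same linear inequalities, with products of first derivatives as sources. Continuity along the segment from $\bar\vartheta$ to $\vartheta$ removes the initial supposition. This proves (10).

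**Step 4: Averages over rows.** Let $f_i(\omega_i)$ be bounded by $CW_i^C$, and let $f$ be such a function of a single row. Put $\xi=N^{-1}\sum_i(f_i-\bar{\mathbb E}f_i)$. Restrict expectations to
$$
\Omega_0=\Big\{|\Delta_0|\le N^{-2/5},\ \max_i|g_i|\le\log N,\ \max_i|g_i'|\le\log N\Big\},
$$
whose complement has superpolynomially small probability. We claim that, for every $p$,
$$
\|\xi\|_{L^p}\le C_pN^{-1/2},\qquad|\mathbb E[\xi f]|\le C/N,\qquad|\mathbb Ef-\bar{\mathbb E}f|\le C/N . \tag{11}
$$

Let $\mathcal G=\sigma(x,g,g')$. By Taylor expansion, $\Delta_0$ is a centered average of independent $\mathcal G$-measurable row terms, plus $O_{L^p}(1/N)$.

Given $\mathcal G$, the rows are independent. Their laws differ from those under $\bar{\mathbb P}$ only through a shift of $w_i'$, which is linear in $\Delta_0$ and at most one. Expanding this Gaussian shift gives
$$
\mathbb E[f_i|\mathcal G]=f_i^0+\Delta_0\cdot f_i^1+O(|\Delta_0|^2f_i^2).
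$$
The $f_i^l$ depend only on the $\mathcal G$-variables of row $i$, have bounded moments, and satisfy $\bar{\mathbb E}f_i^0=\bar{\mathbb E}f_i$.

Thus $\xi$ is the sum of a conditionally centered average, a centered average of independent $\mathcal G$-measurable row terms, and $O_{L^p}(1/N)$. Rosenthal's inequality gives the first bound in (11). In the other two, only the term from the row of $f$ survives, up to $O(1/N)$.

**Step 5: Linear stability.** Let $L_k=\Psi_k'\,\bar{\mathbb E}[\partial_\vartheta\Gamma_k]$, evaluated on the ideal trajectory, and let $L_0=0$. We show that
$$
X_k=L_kX_{<k}+r_k\ \text{ for all }k\quad\Longrightarrow\quad|X_{\le k}|=O_k(|r_{\le k}|). \tag{12}
$$

Inner products involving $g_k$ or $\zeta_k$ have zero expected derivative, so they may be frozen at their ideal values. Then $R_k=1$, $\tilde t_k=0$, $\alpha_k=\chi/\nu$, and
$$
\kappa_k=\sqrt{1-\chi^2/\nu},\qquad t_k=-\alpha_k\langle B,B\rangle^{-1}\langle B,e\rangle .
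$$
Ideally $\chi=\beta_k$ and $\langle B,e\rangle=0$ at the receiver. Also $\ell_k$ carries a factor $\beta_k$. Hence every component of $L_k$ other than the $\alpha$-component is $O_k(\rho^k)$.

For the $\alpha$-component, take $k>8$; earlier steps only affect constants. All remaining inner products in this step are at the sending port and include $\bar{\mathbb E}$.

Let $j_0\in J(k)$ be the reception at port $a$ itself. Ideally $P_ad_k=\phi\,p_{j_0}$ for a bounded constant $\phi$, and $\langle B_a,e_a\rangle=O(\rho^k)$. Differentiating (8), with $\phi$ held fixed, gives
$$
\partial\alpha_k=\frac{\eta}{\|P_a^\perp d_k\|}\,\partial\langle d_k-\phi p_{j_0},e_a\rangle+O_k(\rho^k). \tag{13}
$$

Let $b(j)$ be the receiving port of step $j$, and $\eta_j'$ the value of $\eta'$ at that step. Using the belief at time $k^-$, define
$$
\psi_j=\frac{\eta_j'\beta_j}{\bar c_k}\,u\odot C_{a,b(j)}-\phi\,1_{j=j_0}\mathbf 1 .
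$$
Taylor expansion of $m_a$, using (9) and (10), gives
$$
d_k-\phi p_{j_0}=\sum_{j\in J(k)}\psi_j\odot p_j+(\text{terms linear in }R_j-1,\ \tilde t_j)+O_k(\rho^kW^C). \tag{14}
$$
The remainder bound also holds for its $\vartheta$-derivative.

Insert (7) into (14), and then into (13). The $g_j$ terms have mean zero, since $\psi_j$ and $e_a$ were determined before $g_j$ was drawn. The ideal $\alpha_j$ is $O(\rho^k)$, and the ideal $t_j$ is zero. Conditioning on the observations at time $k^-$ shows that the coefficient of $\partial\alpha_j$ is
$$
\eta\,\langle\psi_j,C_{a,b(j)}\rangle/\|P_a^\perp d_k\|+O_k(\rho^k).
$$
Here we used that the means change by $O(\rho^k)$ in $L^2$ during one sweep.

On the ideal trajectory, $p_j=g_j+O_k(\rho^kW^C)$. So (14) also yields
$$
\|P_a^\perp d_k\|^2=\sum_j\|\psi_j\|^2+O_k(\rho^k),\qquad\langle\psi_{j_0},\mathbf 1\rangle=O_k(\rho^k).
$$
The second identity allows us to replace $C_{aa}$ by $C_{aa}-\mathcal E_a\mathbf 1$.

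Write $X^\alpha$ for the $\alpha$-component of $X$, and $X^\circ$ for the others. Cauchy–Schwarz and (4) now give
$$
|X_k^\alpha|\le\Big(\sum_{j\in J(k)}\partial_{b(j)}G_a(\gamma^*)\,|X_j^\alpha|^2\Big)^{1/2}+O_k\Big(\sum_{j\in J(k)}|X_j^\circ|+\rho^k|X_{<k}|\Big)+|r_k| .
$$

The square of the homogeneous recursion is exactly the linearized state evolution. By Lemma 2(a) and Minkowski's inequality, $|X_k^\alpha|$ is at most a sum of the source terms at steps $l\le k$, with weights $C\rho^{k-l}$. Combining this with $|X_k^\circ|\le|r_k|+O_k(\rho^k|X_{<k}|)$ gives
$$
|X_{\le k}|\le C\sum_{l\le k}(1+l)^C\big(|r_l|+\rho^l|X_{<l}|\big).
$$
Gronwall's inequality proves (12).

**Step 6: Conclusion.** Let $\xi_k$ and $\xi_k'$ be the deviations of $\Gamma_k$ and $\partial_\vartheta\Gamma_k$, evaluated at $\bar\vartheta$, from their $\bar{\mathbb P}$-means. Put $\Xi_k=\sum_{l\le k}(|\xi_l|+|\xi_l'|)$. By (10) and (11), $\|\Xi_k\|_{L^p}=O_k(N^{-1/2})$.

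Let $\Omega\subset\Omega_0$ be the event that $\max_iY_i\le\log N$, that $\Xi_T\le N^{-2/5}$, and that the row averages of the finitely many powers of $W_i$ used here are bounded. The moment bounds give $\mathbb P(\Omega^c)=O(N^{-r})$ for every $r$.

On $\Omega$ we have $kW_i=N^{o(1)}$. While $|\Delta_{<k}|\le N^{-1/3}$, Taylor expansion therefore gives
$$
\Delta_k=L_k\Delta_{<k}+\Psi_k'\xi_k+O_k(\Xi_k^2+|\Delta_{<k}|^2).
$$
By (12) and induction, $|\Delta_{\le k}|=O_k(\Xi_k)$ for all $k\le T$. A second use of (12) gives
$$
\Delta_{\le k}=\Delta_{\le k}^{\rm lin}+O_k(\Xi_k^2),
$$
where $\Delta^{\rm lin}_{\le k}$ is a deterministic linear function of $\xi_{\le k}$ with norm $O_k(1)$.

By (9), the increment of $h$ at step $k$ carries a factor $O(\rho^k)$. Thus, on $\Omega$, the final field satisfies
$$
h_i-\bar h_i=\sum_{k\le T}\rho^k\Big[f_{ki}(\omega_i)\cdot\Delta^{\rm lin}_{\le k}+O_k(W_i^C\,\Xi_k^2)\Big],\qquad f_{ki}=O_k(W_i^C),
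$$
where $\bar h_i$ is the ideal field.

Expand $F_i$ to second order around $\bar h_i$, and apply (11) to the constant and linear terms. Replacing $\Omega$ by $\Omega_0$ in those terms has negligible cost. The total error is at most
$$
C\mathsf aN^{-1}\Big(1+\sum_k\rho^kk^C\Big)^2\le C'\mathsf a/N .\qquad∎
$$

## Appendix C: Proof of Theorems 1 and 2

In each state, let $Z$ be the density of the current data given $A$, relative to $\bar{\mathbb P}$. Define the defect
$$
\mathcal D=\mathbb E\log Z-\Phi(\gamma^*),
$$
and let $\mathcal D_0$ be its initial value. Choose $C_0$ so that the final precisions of Algorithm 1 are within $N^{-4}$ of $\gamma^*$.

**Lower bound on $\mathcal D_0$.** By the definition of mutual information,
$$
\bar{\mathbb E}\log Z_i=\tfrac12\sum_a\gamma_a\bar{\mathbb E}s_{ai}^2-I_i(\gamma). \tag{15}
$$
We have $\|\tilde q_k\|=\|\zeta_k\|$, and the projection of $\tilde q_k$ on earlier directions is centered. So $\mathbb E\|\hat s_e\|^2=\sum\beta_k^2=v_e-1/\eta_e$, where the sum is over the steps on edge $e$.

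Lemma 3 applies to $\log Z_i$, by Step 3 of its proof. Substituting in (6) gives
$$
\mathbb E[\log\hat Z;\Omega]\ge\Phi(\gamma^*)-C . \tag{16}
$$
Lemma 1 and $\mathbb E[1/Z]\le1$ give $\mathbb E[\max(\hat Z,1)/Z]\le2$. By Jensen's inequality, $\mathbb E\log Z\ge\mathbb E[\log\hat Z;\Omega]-\log2$. Hence
$$
\mathcal D_0\ge-C . \tag{17}
$$

**One draw.** Mark quantities after a draw at row $i$ by $+$. Relative to $\bar{\mathbb P}(\cdot|D_i)$, the true conditional density of the new datum is $Z^+/Z$. The sampler's density is $Z_i^+/Z_i$, with both factors evaluated at the current fields and precisions. The expected KL divergence between these laws is
$$
\mathcal K=\mathbb E\log(Z^+/Z)-\mathbb EF,\qquad F=\log(Z_i^+/Z_i).
$$

Lemma 3 applies to $F$ with $\mathsf a=C\sqrt\varepsilon$. In Stages 1 and 2 this follows from Step 3. In Stage 3 both beliefs are Gaussian. The new datum changes the precision by $O(\varepsilon)$, and changes the linear term by $\sqrt\varepsilon$ times a sub-Gaussian variable.

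Off $\Omega$ we need only a lower bound on $F$. The receiving precision is at least $c$, so $\log Z_i\le Ch_i^2$. Also, $\log Z_i^+$ is an explicit quadratic in $h_i$ and either $x_i$ or a Gaussian sufficient statistic. These variables have moments polynomial in $N$, since $\|h_a\|\le C\sum_k\|\zeta_k\|$. So $\mathbb E[F;\Omega^c]\ge-N^{-3}$.

By (15), $\bar{\mathbb E}F=\Phi^+(\gamma^*)-\Phi(\gamma^*)+O(N^{-3})$. The draw changes the maps $G_a$, and hence the fixed point, by $O(\varepsilon/N)$. The potential $\Phi^+$ is stationary at the new fixed point and has Hessian $O(N)$. Evaluating it there instead of at $\gamma^*$ therefore costs $O(\varepsilon^2/N)$. We conclude that
$$
\mathcal K\le\mathcal D^+-\mathcal D+C\sqrt\varepsilon/N . \tag{18}
$$

When the remaining gaps are closed in Stage 3, the KL cost is $\mathbb E\log(Z^+/Z)$. The gaps are $O(1/N)$, so the stationary value of $\Phi$ changes by $O(1)$. This cost is therefore at most $\mathcal D^+-\mathcal D+C$.

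**Flat states.** If the output node is flat, then $\gamma_3^*=\lambda^*$, and $(\gamma_1^*,\gamma_2^*)$ is the fixed point of the reduced SLR instance. Evaluating the Gaussian mutual informations in (5) shows that the old potential exceeds the new one by
$$
\frac M2\log(1+\lambda^*v_4)-\frac12\sum_i\log(1+\lambda^*v_1\sigma_i^2). \tag{19}
$$
The ratio of the old $Z$ to the new $Z$ is a ratio of two centered Gaussian reference densities for the sufficient statistic. The quadratic forms in both densities have true expectation $M$. So the expected log-ratio is also (19), and $\mathcal D$ is unchanged by the reduction.

In the final state, $\gamma_1^*=\lambda^*$ and the observation is $x$ plus white noise. Both $\mathbb E\log Z$ and $\Phi(\gamma^*)$ equal
$$
\frac N2\log(1+\lambda^*v_1)-\sum_{\text{input rows}}I_i(\lambda^*).
$$
Thus the final defect is zero. By data processing, $\mathbb E\log Z$ is finite in every earlier state as well.

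**Summation.** Each of Stages 1 and 2, and each pass of Stage 3, has $O(N)$ draws. Since $\sum_j2^{-j/2}<\infty$, summing (18) and the closing costs gives
$$
0\le\sum\mathcal K\le-\mathcal D_0+C .
$$
Together with (17), this proves
$$
\sum\mathcal K\le C\qquad\text{and}\qquad|\mathcal D_0|\le C .
$$

Let $\mathsf P$ and $\mathsf Q$ be the true and simulated conditional laws, given $(y,A)$, of all generated variables. Include the dithers, which under $\mathsf P$ are independent of everything else. The chain rule gives
$$
\mathbb E\,D(\mathsf P\|\mathsf Q)=\sum\mathcal K\le C . \tag{20}
$$
Data processing gives the first claim of Theorem 2. The second claim is a partial sum of (20).

The first claim of Theorem 1 is $|\mathcal D_0|\le C$. For the second, return to the initial state and let $X=\log Z-\log\hat Z$. The negative parts of $X$ and of $\log Z$ have expectation at most one, by Lemma 1 and $\mathbb E[1/Z]\le1$. Hence (16) gives
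$$
\mathbb E[X;\Omega]\le\mathbb E\log Z+1-\Phi(\gamma^*)+C\le C' .
$$
So $\mathbb E[|X|;\Omega]$ is bounded, and Markov's inequality completes the proof. ∎

## Appendix D: Proof of Theorem 3

Let $r=d\mathsf P/d\mathsf Q$. It is the product of the ratios $Z^+/Z$ divided by the product of the ratios $Z_i^+/Z_i$. The sampler knows the latter ratios.

The former product telescopes to the final $Z$ divided by the initial $Z$, up to the explicit Gaussian ratio in Appendix C. The final $Z$ is a product of scalar integrals. Each run can therefore compute the weight $Zr$, where $Z$ is the initial evidence.

Let $\hat Z_n$ be the average of the $n$ weights, and return one run with probability proportional to its weight. Fix $(y,A)$ and put $\bar r=\hat Z_n/Z$. The negative part of $\log r$ has $\mathsf P$-mean at most one, so
$$
\mathsf P(r>\sqrt n)\le\frac{2\,(D(\mathsf P\|\mathsf Q)+1)}{\log n}.
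$$
The variable $r1_{r\le\sqrt n}$ has $\mathsf Q$-variance at most $\sqrt n$. Therefore
$$
\mathbb E_{\mathsf Q}|\bar r-1|\le n^{-1/4}+2\,\mathsf P(r>\sqrt n).
$$

For any event $E$, the average $n^{-1}\sum_lr_l1_E$ over the runs has mean $\mathsf P(E)$. It differs from $\sum_lr_l1_E/\sum_lr_l$ by at most $|\bar r-1|$. So the same bound controls the total variation error. Average over $(y,A)$ and apply (20). ∎

## Appendix E: Proof of Proposition 1

A fixed point exists because state evolution is monotone and bounded.

For SLR, a sweep is a scalar map. It suffices to show that its slope is less than one at every fixed point, since this also forces uniqueness. At a fixed point, put
$$
g=1/v_2+\gamma_2,\qquad\varpi=\frac\lambda{\lambda+g}\ \ (\lambda\sim\mu),\qquad\Lambda=\frac{\gamma_1|\operatorname{mmse}'(\gamma_1)|}{\operatorname{mmse}(\gamma_1)} .
$$
Let $\bar\varpi$ and $\varpi^*<1$ be the mean and maximum of $\varpi$. The fixed-point equations give $\bar\varpi=\theta\gamma_1\operatorname{mmse}(\gamma_1)=\gamma_1/(\gamma_1+g)$. By (4), the slope is
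$$
\Big(\frac\Lambda{\bar\varpi}-1\Big)\frac{\operatorname{Var}\varpi}{(1-\bar\varpi)^2}\le\frac{(\Lambda-\bar\varpi)(\varpi^*-\bar\varpi)}{(1-\bar\varpi)^2}. \tag{21}
$$

(a) The Brascamp–Lieb inequality bounds the scalar posterior variance by $1/\gamma_1$. So $\Lambda\le1$, and (21) is less than one.

(b) Scale the eigenvalues by $s\to\infty$. Since $\bar\varpi\le\delta_*<\mu((0,\infty))$, we must have $g\ge cs$. Hence $\varpi^*\le1-c$ and $\gamma_1\ge g\bar\varpi\ge cs$, uniformly in $\theta$.

For a finite alphabet, use $\varpi^*\le C\bar\varpi$. Then (21) is at most $C\gamma_1^2|\operatorname{mmse}'(\gamma_1)|$. This tends to zero, because the posterior variance is bounded and its mean decays exponentially.

For a Bernoulli–Gaussian prior, normalize the slab variance to one. Let $o$ be the posterior probability that $x\ne0$, and let $t=h^2/(1+\gamma)$. Then
$$
(1+\gamma)\operatorname{Var}(x|h)=o+o(1-o)t,\qquad\frac o{1-o}=\frac{c\,e^{t/2}}{\sqrt{1+\gamma}} .
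$$
So $\gamma\operatorname{Var}(x|h)\to1_{x\ne0}$ in probability. The convergence also holds in $L^2$, because
$$
\|x-\mathbb E[x|h]\|_{L^p}\le2\|x-h/\gamma\|_{L^p}\le C_p\gamma^{-1/2}. \tag{22}
$$
Thus $\Lambda\to1$, and (21) is at most $(1+o(1))(1-c)$.

(c) At a fixed point let $v=\mathcal E_1=\mathcal E_2$. For SLR take $\gamma_3=1$. The Marchenko–Pastur $R$-transform gives
$$
\gamma_1=\frac{\delta s\gamma_3}{1+s\gamma_3v}.
$$
The identity $\delta\gamma_3\mathcal E_3=\gamma_1v$ then gives $\tau_4=sv$, and $\mathcal E_3=\mathcal E_4$ gives $\gamma_1=\delta s\mathcal F(sv)$. So $v$ is a fixed point of the stated scalar map. It determines all the precisions, which proves uniqueness.

The Jacobian of a sweep in $(\gamma_2,\gamma_4)$ has positive entries, and the iterates increase strictly to the fixed point. Its Perron eigenvalue is therefore at most one. If it equaled one, the linearized fixed-point equations would have a nonzero solution. Differentiating the identities above would then give slope one for the scalar map, a contradiction.

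Finally, $\mathcal F=G_4/(1+\tau G_4)$ is bounded below and Lipschitz by Appendix A, with constants independent of $\delta$. So $\gamma_1\ge c\delta$. By (22), the scalar slope is at most $C\delta/\gamma_1^2\le C'/\delta$, which is less than one for large $\delta$. ∎
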